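\documentclass[11pt, a4paper]{amsart}

\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\G}{\mathbb{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Lie}{Lie}

\numberwithin{equation}{section}

\title[Finitely generated Lie superalgebras]
{Solvability and nilpotency for finitely generated\\ Lie superalgebras and affine supergroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Kurosh problem and the restricted Burnside problem for Lie superalgebras with a polynomial identity, over any field of characteristic $\ne 2$. By the first main theorem, a finitely generated Lie superalgebra whose even part satisfies a polynomial identity is nilpotent (resp., finite-dimensional) if the even commutators in the generators are ad-nilpotent (resp., ad-algebraic). For Lie algebras this is Zelmanov's theorem. Our proof does not rely on that theorem, and it uses neither sandwich elements nor Jordan algebras. By the second main theorem, a finitely generated Lie superalgebra is solvable if its even part is nilpotent, or merely Engel. We deduce solvability and nilpotency criteria for affine supergroups which need not be algebraic.
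\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Throughout, $K$ is a field with $\mathrm{char}\,K\ne 2$. We ask how far solvability and nilpotency of a super-object are decided by its even part.

Much is known in finite dimension. Kac \cite[Proposition 1.3.3]{kac} showed in characteristic zero that a finite-dimensional Lie superalgebra is solvable if its even part is. Masuoka and Zubkov \cite{mz} proved over $K$ that an algebraic supergroup $\G$ is solvable if $\G_{ev}$ is trigonalizable. They also characterized nilpotency of a connected $\G$ through $\G_{ev}$ and its action on $\Lie(\G)_1$. Their proof of solvability is an induction on the odd dimension. Here we replace finite dimension by finite generation, and obtain (1)~a nilpotency criterion and (2)~a solvability theorem for Lie superalgebras, together with (3)~their counterparts for affine supergroups.

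\subsection{Basic definitions}\label{subsec:intro1}
A \emph{Lie superalgebra} $L=L_0\oplus L_1$ is required to satisfy super-skew-symmetry and the super Jacobi identity. Its subalgebras and ideals are understood to be $\mathbb{Z}_2$-graded. The ideal generated by $L_1$ is
\[ J(L)=[L_1,L_1]\oplus L_1. \]
Every generating set $X=X_0\sqcup X_1$ is supposed to consist of even elements and odd elements. The \emph{commutators in} $X$ are the elements of $X$ and their iterated brackets.

A Lie algebra is \emph{PI} if some non-zero element of a free Lie algebra vanishes on it identically. After linearization such an identity may be taken multilinear. A Lie algebra is \emph{Engel} if it satisfies $(\ad a)^n b=0$ for a fixed $n$. Nilpotent Lie algebras are Engel, and Engel Lie algebras are PI. A linear operator is \emph{algebraic} if it is annihilated by a non-zero polynomial.

\subsection{Nilpotency criterion}\label{subsec:intro2}
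Suppose that $L$ is generated by a finite set $X$, and that $L_0$ is PI. The first main result, Theorem \ref{thm:nilpotency}, says that $L$ is nilpotent (resp., finite-dimensional) provided
\begin{itemize}
\item[(i)] every even commutator in $X$ acts on $L_0$ by a nilpotent (resp., algebraic) operator, and
\item[(ii)] every commutator in $X_0$ acts on $L_1$ by a nilpotent (resp., algebraic) operator.
\end{itemize}
These conditions are also necessary. When all generators are odd, (ii) is empty, and the hypotheses concern $L_0$ alone. A consequence is the positive solution of the restricted Burnside problem for Lie superalgebras; see Corollary \ref{cor:burnside}.

For $L_1=0$ the criterion is Zelmanov's theorem \cite[Theorem 1.1]{zel2017}. That theorem extends the work of Kostrikin \cite{kostrikin}, and contains the Lie-theoretic core of the solution \cite{zel1990, zel1991} of the restricted Burnside problem for groups. In characteristic zero, Corollary \ref{cor:burnside} is also accessible through the nilpotency of Engel Lie algebras \cite{zel1988}. To our knowledge the criterion for superalgebras is new in every characteristic, and the corollary is new in positive characteristic.

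The super case is not a formal consequence of the ordinary one, because the even part of a finitely generated Lie superalgebra need not be finitely generated. Indeed, the related nilpotency theorem of Mart\'{\i}nez and Zelmanov \cite{marzel} for Lie algebras of finite width is false for superalgebras \cite{dmcp}.

\subsection{Solvability}\label{subsec:intro3}
The second main result, Theorem \ref{thm:solvability}, drops Condition (ii). It says that if (i) holds in its nilpotent form, then $J(L)$ and $L/J(L)$ are both nilpotent. In particular, every finitely generated Lie superalgebra with nilpotent or Engel even part is solvable. Such a superalgebra can be infinite-dimensional. The conclusion fails already for metabelian even parts (Example \ref{ex:metabelian}), so Kac's criterion itself does not extend to finitely generated superalgebras.

\subsection{Affine supergroups}\label{subsec:intro4}
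Let $\G$ be an affine supergroup which is generated by finitely many elements of $\Lie(\G)$, and suppose that $\G_{ev}$ is nilpotent. Theorem \ref{thm:supergroup} shows that $\G$ is solvable, and that it is nilpotent if the generators are odd. This should be compared with \cite[Corollary 6.3, Theorem 7.4]{mz}, where $\G$ is algebraic.

\subsection{Identities in the tensor square}\label{subsec:intro5}
Zelmanov's proof rests on divided polynomials, sandwich elements and the structure theory of quadratic Jordan algebras. We take from \cite{zel2017} the reduction to a graded just infinite algebra, and the idea of testing polynomials only on elements of large degree. From there on our argument is different, and elementary.

By a theorem of Grishkov \cite{grishkov}, the codimensions of the identities of a PI Lie algebra grow more slowly than $n!/r^n$ for every $r$. In Section \ref{sec:tensor} a dimension count based on this bound produces non-zero polynomial maps into $L\otimes L$ which are killed by all Lie operations of bounded degree. Counting arguments of a related kind occur in Razmyslov's book \cite{razmyslov}. In Section \ref{sec:just_infinite} we evaluate these maps on elements of two very different degrees, so that a single term can be isolated. A first application shows that every multiplication operator of $L$ is a combination of products of boundedly many adjoint operators. A second application gives a contradiction.

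Section \ref{sec:preliminaries} collects preliminaries. The results described above are proved in Sections \ref{sec:nilpotency}--\ref{sec:supergroups}, and Section \ref{sec:counter-examples} contains counter-examples.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{}\label{subsec:operators}
We will use \emph{Jacobson's theorem} \cite[Chapter II, Theorem 1]{jacobson}. It concerns a set $\mathcal{S}$ of nilpotent operators on a finite-dimensional space, such that for all $a,b\in\mathcal{S}$ one has $ab+\gamma ba\in\mathcal{S}$ for some scalar $\gamma$. The conclusion is that all sufficiently long products of elements of $\mathcal{S}$ are zero.

Let a Lie superalgebra $L$ act on a super-vector space, and let $B$ be the unital algebra of operators which it generates. Filter $B$ by the spans of the products of at most $k$ operators from $L$, $k\ge 0$. The associated graded algebra $\gr B$ is super-commutative, and is generated by the image of $L$ in degree one.

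\begin{lemma}\label{lem:PBW}
Suppose that $L_0$ is spanned by elements which act nilpotently. Then the image of any finite-dimensional super-vector subspace of $L$ generates a nilpotent ideal of $\gr B$. In particular, $B$ is finite-dimensional if $L$ is.
\end{lemma}
\begin{proof}
The image in $\gr B$ of an odd element has square zero. The image of an even element is a sum of central nilpotent elements, and so it is nilpotent. In a super-commutative algebra, finitely many even or odd nilpotent elements generate a nilpotent ideal.
\end{proof}

\subsection{}\label{subsec:graded}
We call $L$ \emph{graded} if it is given a grading $L=\bigoplus_{i\ge 1}L(i)$ compatible with the parity. An element is then \emph{homogeneous} if it lies in one of the spaces $L(i)_0$, $L(i)_1$. An ideal is \emph{graded} if it is spanned by homogeneous elements. The \emph{tails} of $L$ are the graded ideals
\[ T_d=\bigoplus_{i\ge d}L(i),\quad d\ge 1. \]
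If $L$ is finitely generated, then each $L(i)$ is finite-dimensional. Such an $L$ is said to be \emph{just infinite} if $\dim L=\infty$ and every non-zero graded ideal includes a tail.

Consider the following condition.
\begin{itemize}
\item[(N)] $L_0$ is spanned by elements $a$, not necessarily homogeneous, such that $\ad a$ is nilpotent on $L$.
\end{itemize}
The next lemma is a variant of the reductions in \cite[Section 2]{zel2017}.

\begin{lemma}\label{lem:tails}
Let $L$ be a finitely generated graded Lie superalgebra which satisfies \textup{(N)}.
\begin{itemize}
\item[(1)] Each tail $T$ is generated as a Lie superalgebra by finitely many homogeneous elements $b_1,\dots,b_s$, and $[T,T]=\sum_j[T,b_j]$ includes a tail.
\item[(2)] If $\dim L=\infty$, then $L$ has a just infinite graded quotient.
\item[(3)] If $L$ is just infinite, then no tail is nilpotent, and every tail has zero centralizer in $L$.
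\end{itemize}
\end{lemma}
\begin{proof}
(1)\ Suppose that $L$ is generated in degrees $\le r$. Then $T=T_d$ is generated as an ideal by the $L(i)$ with $d\le i<d+r$. Thus $T/[T,T]$ is a finitely generated module over the finite-dimensional Lie superalgebra $L/T$. By Lemma \ref{lem:PBW} it is finite-dimensional, so $[T,T]$ includes a tail. Let $b_1,\dots,b_s$ be homogeneous elements which span $T$ modulo $[T,T]$. Induction on the degree shows that they generate $T$. Since $T$ is spanned by the left-normed commutators in the $b_j$, we have $[T,T]=\sum_j[T,b_j]$.

(2)\ If the union of a chain of graded ideals includes a tail, then by (1) so does a member of the chain. Zorn's Lemma therefore gives a graded ideal which is maximal among those including no tail. The quotient by this ideal is just infinite.

(3)\ A nilpotent tail would be finite-dimensional by (1). The centralizer of a tail is a graded ideal. If it were non-zero, some tail would be abelian.
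\end{proof}

\subsection{}\label{subsec:polynomials}
Let $\cP(n)$ be the space of multilinear elements of the free Lie algebra on $t_1,\dots,t_n$. It has a basis consisting of the $(n-1)!$ monomials
\begin{equation}\label{eq:basis}
[t_{i_1},[t_{i_2},\dots[t_{i_{n-1}},t_n]\dots]].
\end{equation}
A Lie superalgebra $L$ is a Lie algebra in the symmetric category of super-vector spaces. Hence each $f\in\cP(n)$ defines an even linear map $f:L^{\otimes n}\to L$. It is computed by substituting the arguments and inserting a sign whenever two odd arguments are interchanged. This evaluation is compatible with substitution of polynomials into one another. The map $f$ is a morphism of $L$-supermodules, so the values of $f$ on an ideal span an ideal.

Let $L$ be graded. We call $f$ a \emph{tail identity} if $f(T_d^{\otimes n})=0$ for some $d$. The tail identities form a subspace of $\cP(n)$. We fix a complement $\cQ(n)$ to this subspace, and set
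\[ c_n=\dim\cQ(n). \]
If no tail is nilpotent, then $c_n\ge 1$ for all $n$.

\section{Identities in the tensor square}\label{sec:tensor}

In this section $L$ is a graded Lie superalgebra such that $L_0$ is PI.

\subsection{}\label{subsec:growth}
For Lie algebras the following bound is due to Grishkov \cite{grishkov}. We give the proof by entire functions known from Razmyslov \cite{razmyslov} and Petrogradsky \cite{petrogradsky}. The passage from $L_0$ to $L$ is in the spirit of Bahturin and Zaicev \cite{bz}.

\begin{lemma}\label{lem:growth}
We have $(c_n/n!)^{1/n}\to 0$ as $n\to\infty$.
\end{lemma}
\begin{proof}
Take a non-zero multilinear identity of $L_0$, say of degree $s$. Its image in the free associative algebra is non-zero. After renumbering the variables we get an equality of operators on $L$,
\begin{equation}\label{eq:weak}
\ad z_1\cdots\ad z_s=\sum_{\sigma\ne 1}\alpha_\sigma\,\ad z_{\sigma(1)}\cdots\ad z_{\sigma(s)},
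\quad z_1,\dots,z_s\in L_0.
\end{equation}

Consider words without repeated letters in the alphabet $1<2<\dots$. A \emph{block} is a non-empty word which begins with its largest letter. An \emph{$r$-chain} is a concatenation of $r$ blocks whose first letters decrease. Let $q_r(n)$ be the number of arrangements of $1,\dots,n$ in which no segment is an $r$-chain.

Fix the parities of arguments $x_1,\dots,x_{n+1}\in L$. Attach to each arrangement $i_1\dots i_n$ of $1,\dots,n$ the multilinear map $\ad x_{i_1}\cdots\ad x_{i_n}(x_{n+1})$. Suppose that an arrangement contains a $2s$-chain. Among the $2s+1$ initial parts of this chain which consist of whole blocks, $s+1$ have the same total parity. A concatenation of consecutive blocks of a chain is again a block. Hence the arrangement contains an $s$-chain $u_1\dots u_s$ in which every block has even total parity.

Let $z_j\in L_0$ be the left-normed commutator of the $x_i$, taken in the order given by $u_j$. When $\ad z_j$ is expanded, the word $u_j$ occurs with coefficient $1$, and every other word begins with a smaller letter. Substitute these $z_j$ into \eqref{eq:weak}. This expresses the map attached to our arrangement through maps attached to lexicographically smaller ones. By induction, the arrangements without $2s$-chains span all these maps. Using the basis \eqref{eq:basis} and summing over the choices of parities, we obtain
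\begin{equation}\label{eq:cq}
c_{n+1}\le 2^{n+1}q_{2s}(n).
\end{equation}

Set $Q_r(z)=\sum_{n\ge 0}q_r(n)z^n/n!$, so that $Q_1=1$. Let $r\ge 2$, and write an arrangement without $r$-chains as $v\,\ell\,v'$, where $\ell$ is its largest letter. Then $v$ contains no $r$-chain. Moreover, $v'$ contains no $(r-1)$-chain, since $\ell$ and the letters between $\ell$ and such a chain would form a further block. It follows that $Q_r'\le Q_rQ_{r-1}$ coefficientwise, whence
\[ Q_r(z)\le\exp\int_0^zQ_{r-1}(\zeta)\,d\zeta \]
coefficientwise. By induction every $Q_r$ is an entire function. Together with \eqref{eq:cq} this proves the lemma.
\end{proof}

Allowing a fixed number of unrestricted arguments costs only a polynomial factor.

\begin{lemma}\label{lem:parameters}
Let $n\ge 1$ and $k\ge 0$. The polynomials in $\cP(n+k)$ which vanish on $T_d^{\otimes n}\otimes L^{\otimes k}$ for some $d$ form a subspace of codimension at most $(n+k)^kc_n$.
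\end{lemma}
\begin{proof}
A Lie monomial which involves one of $t_1,\dots,t_n$ is a linear combination of monomials in elements of the form
\[ t_i'=\ad t_{j_1}\cdots\ad t_{j_r}(t_i),\quad i\le n<j_1,\dots,j_r,\quad r\ge 0. \]
This follows by induction on the length, because the adjoint operator of a monomial in the $t_j$, $j>n$, is a combination of products of the derivations $\ad t_j$. Thus $\cP(n+k)$ is spanned by the polynomials $f(t_1',\dots,t_n')$, where $f\in\cP(n)$ and each $j>n$ is used exactly once. There are $n(n+1)\cdots(n+k-1)$ choices of $(t_1',\dots,t_n')$. Since tails are ideals, $f(t_1',\dots,t_n')$ lies in the subspace in question whenever $f$ is a tail identity.
\end{proof}

\subsection{}\label{subsec:tensor}
For $m\ge 1$ define
\[ W_m=\bigoplus_I\cQ(m)\otimes\cQ(m),\qquad \dim W_m=\binom{2m}{m}c_m^2, \]
where $I$ runs over the $m$-element subsets of $\{1,\dots,2m\}$. Let $w=(w_I)\in W_m$, and let $x=(x_1,\dots,x_{2m})$ be a tuple of homogeneous elements of $L$. Write $x_I$ and $x_{I'}$ for the subtuples indexed by $I$ and by its complement $I'$. If $w_I=\sum_jf_j\otimes g_j$, we set
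\[ w_I(x)=\pm\sum_jf_j(x_I)\otimes g_j(x_{I'}),\qquad w(x)=\sum_Iw_I(x). \]
The sign is the one produced by the super-symmetry when $x$ is rearranged into $(x_I,x_{I'})$. Both tensors lie in $L\otimes L$.

\begin{prop}\label{prop:tensor}
Suppose that no tail of $L$ is nilpotent, and let $N\ge 0$. There exist $m,e\ge 1$ and $0\ne w\in W_m$ such that
\[ \Phi(w(x)\otimes y)=0 \]
for all $k\le N$, all $\Phi\in\cP(2+k)$, all $y\in L^{\otimes k}$, and all tuples $x$ of homogeneous elements of $T_e$.
\end{prop}
\begin{proof}
The left-hand side is the value at $(x,y)$ of a polynomial in $\cP(2m+k)$ which depends bilinearly on $w$ and $\Phi$. Let $\Phi$ run over a basis of each $\cP(2+k)$, $k\le N$. By Lemma \ref{lem:parameters}, those $w$ which have the required property for some $e$ form a subspace of $W_m$ of codimension at most
\[ \sum_{k=0}^N(k+1)!\,(2m+k)^kc_{2m}\le Cm^Nc_{2m}, \]
where $C$ depends only on $N$.

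Suppose that this subspace is zero for every $m$. Then the positive numbers $a_n=c_n/n!$ satisfy $a_m^2\le Cm^Na_{2m}$. For $\ell_j=2^{-j}\log a_{2^j}$ this reads
\[ \ell_{j+1}\ge\ell_j-2^{-j-1}\log(2^{jN}C). \]
The subtracted terms have a finite sum, so the sequence $\ell_j$ is bounded below. But $\ell_j\to-\infty$ by Lemma \ref{lem:growth}.
\end{proof}

\section{Just infinite Lie superalgebras}\label{sec:just_infinite}

For a graded Lie superalgebra $L$ we need one more condition.
\begin{itemize}
\item[(E)] $L_0$ is spanned by a set $S$ of homogeneous elements which is closed under the bracket, and such that $\ad s$ is nilpotent on $L_0$ for every $s\in S$.
\end{itemize}
The goal of this section is the following.

\begin{prop}\label{prop:core}
Let $L$ be a finitely generated graded Lie superalgebra which satisfies \textup{(N)} and \textup{(E)}. If $L_0$ is PI, then $L$ is finite-dimensional.
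\end{prop}

The hypotheses are preserved by extension of the base field and by passage to graded quotients. In view of Lemma \ref{lem:tails} (2), we assume for the rest of the section that $K$ is algebraically closed, and that $L$ is just infinite and satisfies the hypotheses. We will reach a contradiction.

Let $A$ be the unital algebra of operators on $L$ generated by $\ad L$. It is graded by degree and parity.

\subsection{}\label{subsec:density}
We first prove a density property of the $A$-module $L$. It depends on a fact about finite-dimensional superalgebras.

\begin{lemma}\label{lem:perfect}
Let $\g\ne 0$ be a finite-dimensional Lie superalgebra over an algebraically closed field $F$ of characteristic $\ne 2$. If $\g_0$ is nilpotent, then $[\g,\g]\ne\g$.
\end{lemma}
\begin{proof}
Suppose the contrary. Passing to a quotient, we may assume that $\g$ is simple and not abelian. If all even elements were ad-nilpotent, then so would be all odd elements, and $\g$ would be nilpotent by Jacobson's theorem. Hence there is $a\in\g_0$ such that $\ad a$ has an eigenvalue $\lambda\ne 0$.

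Let $\g^\mu$ denote the generalized eigenspaces of $\ad a$. We have $[\g^\mu,\g^\nu]\subset\g^{\mu+\nu}$ and $\g_0\subset\g^0$. Therefore $V=\g^\lambda$ and $W=\g^{-\lambda}$ are purely odd, and
\begin{equation}\label{eq:odd_commute}
[\g_1^\mu,\g_1^\nu]=0\quad\text{unless}\quad\mu+\nu=0.
\end{equation}
Let $V'\subset V$ be a non-zero $\g_0$-submodule. We claim that
\[ M=V'+[W,V']+[W,[W,V']] \]
is an ideal. It is stable under $\g_0$. It is stable under $W$, since the last summand lies in $W$ and $[W,W]=0$. Let $u\in\g_1^\mu$ with $\mu\ne-\lambda$. Then $[u,V']=0$ by \eqref{eq:odd_commute}, and $[u,W]\subset\g_0$. The Jacobi identity gives $[u,[W,V']]\subset V'$, and then $[u,[W,[W,V']]]\subset[W,V']$. This proves the claim.

Thus $M=\g$. It follows that $V'=V$ and $\g_0=[W,V]$. So $V$ is a simple $\g_0$-module, $W\ne 0$, and by symmetry $W$ is simple too. Composition with the bracket embeds $(\g_0/[\g_0,\g_0])^*$ into the space of invariant pairings $V\times W\to F$, which has dimension at most one by Schur's Lemma. The nilpotent Lie algebra $\g_0$ is therefore generated by one element, so $\g_0=Fa$. Then $V=Fv$ and $W=Fw$, where we may suppose $[v,w]=a$. Now \eqref{eq:odd_commute} gives the contradiction
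\[ -\lambda v=[v,[v,w]]=\tfrac12[[v,v],w]=0. \qedhere \]
\end{proof}

\begin{lemma}\label{lem:centroid}
Let $M\ne 0$ be a graded ideal of $L$. Let $\varphi:M\to L$ be a linear map, homogeneous for degree and parity, such that
\[ \varphi[x,y]=[x,\varphi y],\quad x\in L,\ y\in M. \]
Then $\varphi$ is a scalar multiple of the inclusion.
\end{lemma}
\begin{proof}
We may suppose $\varphi\ne 0$. Then $\varphi$ is injective. Indeed, a non-zero kernel would include a tail, and the image would be a non-zero graded ideal of finite dimension. Write $|\cdot|$ for parities. Super-skew-symmetry gives
\begin{equation}\label{eq:left}
\varphi[x,y]=(-1)^{|\varphi||y|}[\varphi x,y]
\end{equation}
for homogeneous $x\in M$ and $y\in L$.

Suppose that $\varphi$ is odd, and let $x,y\in M$ be homogeneous. Applying the two rules in the two possible orders, we find that $\varphi(\varphi[x,y])$ equals both $(-1)^{|y|+1}[\varphi x,\varphi y]$ and $(-1)^{|y|}[\varphi x,\varphi y]$. Hence it is zero, and $M$ is abelian. This contradicts Lemma \ref{lem:tails} (3), so $\varphi$ is even.

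If $\varphi$ has degree zero, it has an eigenvalue $\lambda$ on some finite-dimensional space $M\cap L(i)$. Then $\varphi-\lambda$ is not injective, and so it is zero.

It remains to exclude a non-zero degree. Replacing $\varphi$ by $\varphi^{-1}:\varphi(M)\to L$ if necessary, we may suppose that the degree is positive. Take a tail $T\subset M$. Then $\varphi(T)\subset T$, and $\varphi(T)$ includes a tail. Hence $T$ is a finitely generated module over the polynomial ring $K[\varphi]$. It is torsion-free, since $\varphi$ is injective and raises the degree. By \eqref{eq:left} the bracket of $T$ is $K[\varphi]$-bilinear.

Let $F$ be an algebraic closure of $K(\varphi)$. Then $\g=T\otimes_{K[\varphi]}F$ is a non-zero finite-dimensional Lie superalgebra over $F$. The module $T/[T,T]$ is finite-dimensional over $K$ by Lemma \ref{lem:tails} (1). It is therefore torsion, and $[\g,\g]=\g$. The even part $\g_0$ is spanned by the image of $S\cap T$, where $S$ is as in (E). By Jacobson's theorem $\g_0$ is nilpotent, contrary to Lemma \ref{lem:perfect}.
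\end{proof}

The usual proof of the density theorem now applies.

\begin{lemma}\label{lem:density}
Let $v_1,\dots,v_r\in L$ be linearly independent homogeneous elements. There is a homogeneous $\theta\in A$ such that $\theta v_1\ne 0$ and $\theta v_j=0$ for $j>1$.
\end{lemma}
\begin{proof}
It suffices to find any such $\theta$, since one of its homogeneous components will then do. We use induction on $r$, taking $\theta=1$ for $r=1$. Let $\mathfrak{a}\subset A$ be the annihilator of $v_3,\dots,v_r$. By the induction hypothesis the graded ideal $\mathfrak{a}v_2$ of $L$ is non-zero. If the assertion fails, then $\theta v_2\mapsto\theta v_1$, $\theta\in\mathfrak{a}$, is a well-defined map as in Lemma \ref{lem:centroid}. It is thus multiplication by some $\lambda\in K$. The element $v_1-\lambda v_2$ is homogeneous, because $v_1$ and $v_2$ have the same degree and parity if $\lambda\ne 0$. It is killed by $\mathfrak{a}$. This contradicts the induction hypothesis for $v_1-\lambda v_2,v_3,\dots,v_r$.
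\end{proof}

\subsection{}\label{subsec:separation}
Let $A$ act on the second factor of $L\otimes L$ by
\[ (1\otimes\theta)(a\otimes b)=(-1)^{|\theta||a|}a\otimes\theta b. \]

Suppose that $0\ne w\in W_m$ and $e\ge 1$ are given, and fix $I$ with $w_I\ne 0$. By the degree of a tuple we mean the sum of the degrees of its entries. A tuple $x=(x_1,\dots,x_{2m})$ of non-zero homogeneous elements of $T_e$ will be called \emph{separated} if
\[ \deg x_j>\deg x_I\quad\text{for all}\ j\notin I. \]
Every $m$-element subset $I_1\ne I$ contains an index outside $I$. For a separated tuple we therefore have
\begin{equation}\label{eq:separated}
\deg x_{I_1}>\deg x_I,\qquad \deg x_{I_1'}<\deg x_{I'}\qquad(I_1\ne I).
\end{equation}

\begin{lemma}\label{lem:separation}
Let $R\subset L\otimes L$ be a subspace stable under $1\otimes A$. Suppose that for each separated tuple $x$, it contains $w(x)$ or $w_I(x)$. Then the subspace
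\[ R^\flat=\{b\in L\mid b\otimes T_d\subset R\ \text{for some}\ d\} \]
includes a tail.
\end{lemma}
\begin{proof}
Write $w_I=\sum_{j=1}^rf_j\otimes g_j$, where both the $f_j$ and the $g_j$ are linearly independent in $\cQ(m)$. Fix an $m$-tuple $y$ of non-zero homogeneous elements of $T_e$, and an integer $t>\deg y$. Let $z$ be any $m$-tuple of non-zero homogeneous elements of $T_t$. The tuple $x$ with $x_I=y$ and $x_{I'}=z$ is separated.

The elements $g_j(z)$ lie in a single homogeneous component $V$ of $L$. Let $\lambda$ be a non-zero linear form on $V$. Apply Lemma \ref{lem:density} to a vector $v_1\in V$ with $\lambda(v_1)=1$, together with a homogeneous basis of $\mathrm{Ker}\,\lambda\oplus\bigoplus_{i<\deg z}L(i)$. We obtain a homogeneous $\theta\in A$ which kills $L(i)$ for $i<\deg z$, and which acts on $V$ by $v\mapsto\lambda(v)u$, where $u=\theta v_1\ne 0$. By \eqref{eq:separated},
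\[ (1\otimes\theta)w(x)=(1\otimes\theta)w_I(x)=\pm\sum_j\lambda(g_j(z))f_j(y)\otimes u. \]
This tensor lies in $R$. Since the graded ideal $Au$ includes a tail, it follows that
\begin{equation}\label{eq:flat}
\sum_j\lambda(g_j(z))f_j(y)\in R^\flat.
\end{equation}

No non-trivial linear combination of the $g_j$ vanishes on $T_t^{\otimes m}$. Hence the vectors $(\lambda(g_j(z)))_j$ span $K^r$ as $z$ and $\lambda$ vary. So \eqref{eq:flat} implies $f_1(y)\in R^\flat$. As $y$ was arbitrary, $R^\flat$ includes the graded ideal $f_1(T_e^{\otimes m})$. This ideal is non-zero, because $f_1$ is not a tail identity.
\end{proof}

\subsection{}\label{subsec:length}
We now combine Proposition \ref{prop:tensor} with Lemma \ref{lem:separation}, twice. The proposition is applicable by Lemma \ref{lem:tails} (3).

\begin{lemma}\label{lem:length}
There is $N$ such that $A$ is spanned by the products $\ad y_1\cdots\ad y_k$ with $y_i\in L$ and $0\le k\le N$.
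\end{lemma}
\begin{proof}
Define $\mu:L\otimes L\to A$ by $\mu(a\otimes b)=\ad a\,\ad b$. Let $Z(i,j)$ be the space of those $\tau\in L(i)\otimes L(j)$ for which
\[ \mu(\tau)\in\sum_{0<h<j}\mu\bigl(L(i+h)\otimes L(j-h)\bigr), \]
and set $Z=\bigoplus_{i,j}Z(i,j)$. For a homogeneous $z\in L(n)$ we have the following equality, with a super-commutator on the right:
\[ \mu((1\otimes\ad z)\tau)=[\ad z,\mu(\tau)]-\mu((\ad z\otimes 1)\tau). \]
If $\tau\in Z(i,j)$, then the right-hand side is the image under $\mu$ of a sum of tensors of total degree $i+j+n$ whose first factors have degree $>i$. Thus $(1\otimes\ad z)\tau\in Z(i,j+n)$, and $Z$ is stable under $1\otimes A$. For homogeneous $u$, the operators $\ad u\otimes 1$ and $1\otimes\ad z$ commute up to sign. Hence
\[ R=\{\tau\in L\otimes L\mid(\ad u\otimes 1)\tau\in Z\ \text{for all}\ u\in L\} \]
is stable under $1\otimes A$ as well.

Take $w$ and $e$ from Proposition \ref{prop:tensor} with $N=2$, and fix $I$ with $w_I\ne 0$. The choice $\Phi=[[t_3,t_1],[t_2,t_4]]$ shows that
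\[ \mu((\ad u\otimes 1)w(x))=0 \]
for every homogeneous $u\in L$ and every separated $x$. By \eqref{eq:separated} this implies $w_I(x)\in R$. Lemma \ref{lem:separation} gives a tail $T\subset R^\flat$. Choose $b_1,\dots,b_s\in T$ as in Lemma \ref{lem:tails} (1). Then $[T,b_j]\otimes T_d\subset Z$ for all $j$ and all large $d$. Since $\sum_j[T,b_j]$ includes a tail, there is $d$ with
\[ T_d\otimes T_d\subset Z. \]

Set $U=\bigoplus_{j<d}L(j)$. By the definition of $Z$ and induction on $j$, we have
\[ \mu(L(i)\otimes L(j))\subset\mu(L\otimes U)\quad\text{for all}\ i\ge d,\ j\ge 1. \]
Filter $A$ as in Section \ref{subsec:operators}. The last inclusion shows that the whole component of degree two of $\gr A$ lies in the ideal generated by the image of $U$. That ideal is nilpotent, by (N) and Lemma \ref{lem:PBW}. Since $\gr A$ is generated in degree one, it vanishes in all large degrees.
\end{proof}

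\begin{proof}[Proof of Proposition \ref{prop:core}]
Take $w$ and $e$ from Proposition \ref{prop:tensor}, now with the $N$ of Lemma \ref{lem:length}. Let $\beta:L\otimes L\to L$ be the bracket, and set
\[ R=\{\tau\in L\otimes L\mid\beta((1\otimes\theta)\tau)=0\ \text{for all}\ \theta\in A\}. \]
This subspace is stable under $1\otimes A$. For $0\le k\le N$ let
\[ \Phi=[t_1,\ \ad t_3\cdots\ad t_{k+2}(t_2)]. \]
If $x$ is a tuple of homogeneous elements of $T_e$, and $y_1,\dots,y_k\in L$ are homogeneous, then
\[ \beta((1\otimes\ad y_1\cdots\ad y_k)w(x))=\pm\Phi(w(x)\otimes y_1\otimes\dots\otimes y_k)=0. \]
Hence $w(x)\in R$ by Lemma \ref{lem:length}. Lemma \ref{lem:separation} gives an element $b\ne 0$ and a tail $T$ with $b\otimes T\subset R$. In particular $[b,T]=0$, which contradicts Lemma \ref{lem:tails} (3).
\end{proof}

\section{Nilpotency criterion for Lie superalgebras}\label{sec:nilpotency}

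\subsection{}\label{subsec:nilpotency}
We can now prove the first main result.

\begin{theorem}\label{thm:nilpotency}
Let $L$ be a Lie superalgebra generated by a finite set $X=X_0\sqcup X_1$, such that $L_0$ is PI. Assume that
\begin{itemize}
\item[(i)] $\ad s$ is nilpotent (resp., algebraic) on $L_0$ for every even commutator $s$ in $X$, and
\item[(ii)] $\ad s$ is nilpotent (resp., algebraic) on $L_1$ for every commutator $s$ in $X_0$.
\end{itemize}
Then $L$ is nilpotent (resp., finite-dimensional).
\end{theorem}
\begin{proof}
\emph{Step 1.}\quad We reduce both versions to one statement about graded superalgebras.

In the nilpotent version, let $L'$ be the subalgebra of $L\otimes tK[t]$ generated by $X\otimes t$. It is graded, it maps onto $L$, and it inherits (i), (ii) and the multilinear identities of $L_0$. If $L'$ is finite-dimensional, then it is nilpotent, and so is $L$.

In the algebraic version, let $F_i$ be the span of the commutators in $X$ of length $\le i$, and set $L'=\bigoplus_{i\ge 1}F_i/F_{i-1}$. This has the same dimension as $L$, and $L'_0$ inherits the multilinear identities of $L_0$. Let $s$ be an even commutator of length $\ell$, and suppose that $(\ad s)^r$ is a linear combination of lower powers on $L_\epsilon$, where $\epsilon\in\{0,1\}$. Then $(\ad s)^r$ maps $F_i\cap L_\epsilon$ into $F_{i+(r-1)\ell}$. So the corresponding commutator of $L'$ acts nilpotently on $L'_\epsilon$.

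We may therefore assume that $L$ is graded, that $X\subset L(1)$, and that (i) and (ii) hold in their nilpotent form. We have to show $\dim L<\infty$. Condition (E) holds for the set $S$ of even commutators in $X$. By Proposition \ref{prop:core} it suffices to verify (N).

\emph{Step 2.}\quad If $L_1=0$, then (N) follows from (E). This proves the theorem for Lie algebras.

\emph{Step 3.}\quad In general, let $x$ be any element of $L_1$. Then $[x,x]$ lies in a subalgebra $H\subset L_0$ generated by finitely many elements of $S$. By Step 2, $H$ is finite-dimensional. It is spanned by elements of $S$. Lemma \ref{lem:PBW} shows that the algebra of operators on $L_0$ generated by $\ad H$ is finite-dimensional. That algebra is graded, so its part of positive degree is nilpotent. In particular $\ad[x,x]=2(\ad x)^2$ is nilpotent on $L_0$, say $(\ad x)^{2r}L_0=0$. Then
\[ (\ad x)^{2r+1}L_1\subset(\ad x)^{2r}L_0=0. \]
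Hence $\ad[x,x]$ is nilpotent on all of $L$.

The elements $[x,x]$ span $[L_1,L_1]$. Since $L/J(L)$ is generated by $X_0$, the space $L_0$ is spanned by $[L_1,L_1]$ and the commutators in $X_0$. The latter are ad-nilpotent on $L$ by (i) and (ii). This proves (N).
\end{proof}

\begin{rem}\label{rem:char2}
The assumption $\mathrm{char}\,K\ne 2$ was used only in connection with odd elements. For Lie algebras the proof is valid over every field, so it yields the whole of Zelmanov's theorem \cite[Theorem 1.1]{zel2017}. It does not provide an explicit bound for the nilpotency class.
\end{rem}

\subsection{}\label{subsec:burnside}
The following solves the restricted Burnside problem for Lie superalgebras.

\begin{corollary}\label{cor:burnside}
Given $m,n\ge 1$, there is a number $c(m,n)$, independent of $K$, with the following property. A Lie superalgebra $L$ generated by $m$ even or odd elements is nilpotent of class at most $c(m,n)$ if
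\begin{itemize}
\item[(a)] $(\ad a)^nL=0$ for all $a\in L_0$, or
\item[(b)] the generators are odd, and $(\ad a)^nL_0=0$ for all $a\in L_0$.
\end{itemize}
\end{corollary}
\begin{proof}
By Theorem \ref{thm:nilpotency} each such $L$ is nilpotent. Suppose that there is a sequence of them, over varying fields, whose classes tend to infinity. We may assume that the same alternative holds throughout, and that the parities of the generators are fixed. A non-principal ultraproduct of the sequence is a Lie superalgebra over a field of characteristic $\ne 2$. Its subalgebra generated by the $m$ sequences of generators satisfies (a) or (b), and so it is nilpotent, say of class $c$. The finitely many commutators of length $c+1$ in the generators then vanish in infinitely many members of the sequence. This is a contradiction.
\end{proof}

We also obtain the PI case of Jacobson's problem for restricted Lie superalgebras.

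\begin{corollary}\label{cor:restricted}
Let $\mathrm{char}\,K=p>2$, and let $L$ be a finitely generated restricted Lie superalgebra. Suppose that $L_0$ is PI, and that the iterated $p$-th powers of each even element span a finite-dimensional space. Then $L$ is finite-dimensional.
\end{corollary}
\begin{proof}
Since $\ad(a^{[p]})=(\ad a)^p$, every even element is ad-algebraic on $L$. By Theorem \ref{thm:nilpotency} the commutators in the generators span a finite-dimensional subalgebra $L'$. Jacobson's formula for the $p$-th power of a sum shows that $L$ is spanned by $L'$ and the iterated $p$-th powers of a basis of $L'_0$.
\end{proof}

\section{Solvability of Lie superalgebras with Engel even part}\label{sec:solvability}

In the second main result nothing is assumed about the action of $L_0$ on $L_1$.

\begin{theorem}\label{thm:solvability}
Let $L$ be a Lie superalgebra generated by a finite set $X$. Assume that $L_0$ is PI, and that $\ad s$ is nilpotent on $L_0$ for every even commutator $s$ in $X$. Then $J(L)$ and $L/J(L)$ are nilpotent. In particular, $L$ is solvable.
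\end{theorem}

Let $H$ be the subalgebra generated by $X_0$. By Theorem \ref{thm:nilpotency} it is nilpotent and finite-dimensional. Since $H$ maps onto $L/J(L)$, only $J(L)$ needs attention. We treat positive characteristic first, and deduce characteristic zero from it.

\begin{lemma}\label{lem:square}
Let $E$ be an even derivation of a Lie superalgebra $L$ such that $EL_0=0$. For $u,v,w\in L_1$ set $\{u,v,w\}=[[u,v],w]$. Then
\[ E^2\{u,v,w\}=\{E^2u,v,w\}=\{u,E^2v,w\}=\{u,v,E^2w\}. \]
\end{lemma}
\begin{proof}
On the space of trilinear maps $L_1\times L_1\times L_1\to L_1$, let $e_i$ be the operator of composing with $E$ in the $i$-th argument. These three operators commute. Consider the maps
\[ P_1=[[v,w],u],\quad P_2=[[w,u],v],\quad P_3=[[u,v],w] \]
of the arguments $(u,v,w)$. The Jacobi identity reads $P_1+P_2+P_3=0$. Since $E$ kills $[L_1,L_1]$, we have
\[ (e_2+e_3)P_1=(e_1+e_3)P_2=(e_1+e_2)P_3=0. \]
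It follows that $(e_2+e_3)(e_1+e_3)P_3=0$. As $e_2P_3=-e_1P_3$, this gives $e_1^2P_3=e_2^2P_3=e_3^2P_3$. Finally, $E\{u,v,w\}=\{u,v,Ew\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:solvability} in characteristic $p>2$]
Choose a basis $a_1,\dots,a_r$ of $H$ consisting of commutators in $X_0$. Choose a power $q$ of $p$ such that each $E_i=(\ad a_i)^q$ kills $L_0$. The $E_i$ are derivations of $L$. They commute with $\ad L_0$, since $[E_i,\ad a]=\ad(E_ia)=0$ for $a\in L_0$. Let $C$ be the commutative unital algebra of operators on $L_1$ generated by $E_1^2,\dots,E_r^2$. By Lemma \ref{lem:square} the triple product on $L_1$ is $C$-trilinear.

Let $V\subset L_1$ be the $H$-submodule generated by $X_1$. The subalgebra generated by $V$ is normalized by $X$, so it is an ideal. The quotient by this ideal is generated by $X_0$, and is purely even. Hence $V$ generates $J(L)$. The ordered monomials in the $\ad a_i$ span the algebra of operators generated by $H$. Therefore $V$ is generated as a $C$-module by the finite set
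\[ Y=\{(\ad a_1)^{k_1}\cdots(\ad a_r)^{k_r}x\mid x\in X_1,\ 0\le k_i<2q\}. \]

The elements of $Y$ are odd commutators in $X$. By Theorem \ref{thm:nilpotency} they generate a nilpotent subalgebra. So for some odd number $n$, all left-normed commutators of length $n$ in $Y$ vanish. A left-normed commutator of odd length in odd elements is an iterated triple product, and is thus $C$-multilinear. Consequently all left-normed commutators of length $n$ in $V$ vanish, and $J(L)$ is nilpotent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:solvability} in characteristic zero]
Let $h\in\cP(r)$ be a non-zero identity of $L_0$, scaled so that one of its coefficients in the basis \eqref{eq:basis} is $1$. Let $R\subset K$ be the subring generated by these coefficients and by $1/6$. For each even formal commutator $s$ in $X$, choose $n(s)$ with $(\ad s)^{n(s)}L_0=0$. Let $\mathcal{L}$ be the Lie superalgebra over $R$ with generators $X$ and relations
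\[ h(s_1,\dots,s_r)=0,\qquad(\ad s)^{n(s)}s'=0, \]
where $s,s',s_1,\dots,s_r$ run over the even formal commutators. Then $L$ is a quotient of $\mathcal{L}\otimes_RK$. The relations are homogeneous in each generator. Hence $\mathcal{L}=\bigoplus_{i,j}\mathcal{L}(i,j)$, where $\mathcal{L}(i,j)$ is the finitely generated $R$-module spanned by the commutators with $i$ even and $j$ odd letters.

Let $\mathfrak{m}$ be a maximal ideal of $R$. Since $R$ is a finitely generated ring, $R/\mathfrak{m}$ is a finite field, and its characteristic is at least $5$. The Lie superalgebra $\mathcal{L}/\mathfrak{m}\mathcal{L}$ satisfies the hypotheses of the theorem. By the case already proved, the $n$-th term of the lower central series of $J(\mathcal{L}/\mathfrak{m}\mathcal{L})$ is zero for some $n$. That term contains every commutator with at least $n$ odd letters. Thus
\[ \mathcal{L}(i,j)=\mathfrak{m}\mathcal{L}(i,j)\quad\text{for all}\ i\ge 0,\ j\ge n. \]
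By Nakayama's Lemma each of these modules is killed by a non-zero element of $R$, and so it vanishes after tensoring with $K$. Hence all commutators in $X$ with at least $n$ odd letters are zero in $L$. Since $J(L)$ is spanned by the commutators with at least one odd letter, it is nilpotent.
\end{proof}

No finiteness assumption is made in the next result.

\begin{corollary}\label{cor:local}
Let $L$ be a Lie superalgebra such that $L_0$ is Engel. Then $L$ is locally solvable, and both $J(L)$ and $L/J(L)$ are locally nilpotent. Moreover, $L$ is not a non-abelian simple Lie superalgebra.
\end{corollary}
\begin{proof}
Apply Theorem \ref{thm:solvability} to the finitely generated subalgebras $M\subset L$, and note that $J(L)$ is the directed union of the $J(M)$. This proves the first assertions.

If $L$ is simple, then $J(L)$ equals $0$ or $L$, so that $L$ is locally nilpotent. Suppose $[x,y]\ne 0$ for even or odd elements $x$, $y$. Then $x$ lies in the ideal generated by $[x,y]$, and this holds already in a finitely generated subalgebra $M$ containing $x$ and $y$. By induction $x$ lies in every term of the lower central series of $M$. Hence $x=0$, a contradiction.
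\end{proof}

\section{Application to affine supergroups}\label{sec:supergroups}

We use the terminology of \cite{mz}. Let $\G$ be an affine supergroup, not necessarily algebraic, with Hopf superalgebra $K[\G]$. Its Lie superalgebra is $\Lie(\G)=(K[\G]^+/(K[\G]^+)^2)^*$, and $\Lie(\G)_0=\Lie(\G_{ev})$.

We say that $\G$ is \emph{nilpotent} (resp., \emph{solvable}) \emph{of length at most} $r$ if all the groups $\G(R)$ are so, where $R$ runs over the super-commutative superalgebras. The same property then holds for $\Lie(\G)$. Indeed, let $\epsilon_1,\dots,\epsilon_k$ be square-zero variables of the same parities as $x_1,\dots,x_k\in\Lie(\G)$. An iterated group commutator of the points $1+\epsilon_ix_i$, each used once, equals $1\pm\epsilon_1\cdots\epsilon_kz$, where $z$ is the corresponding commutator of the $x_i$.

We say that $\G$ is \emph{generated by} a set $X$ of even or odd elements of $\Lie(\G)$, if no proper closed super-subgroup $\mathbb{H}$ satisfies $X\subset\Lie(\mathbb{H})$. For example, in characteristic zero a connected algebraic supergroup is generated by a basis of its Lie superalgebra. In positive characteristic the same is true of an infinitesimal supergroup of height one.

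\begin{lemma}\label{lem:transfer}
Suppose that $\G$ is generated by $X$, and let $L\subset\Lie(\G)$ be the subalgebra generated by $X$. If $L$ is nilpotent (resp., solvable) of length at most $r$, then so is $\G$.
\end{lemma}
\begin{proof}
Let $U=U(L)$ be the enveloping superalgebra. The PBW Theorem holds for it, also in characteristic $3$, since $L$ embeds in the associative superalgebra $K[\G]^*$. There is a Hopf pairing $U\times K[\G]\to K$. The elements of $K[\G]$ orthogonal to $U$ form a Hopf super-ideal, and the Lie superalgebra of the corresponding closed super-subgroup contains $X$. This super-ideal is therefore zero. It follows that $K[\G]^{\otimes k}\to(U^{\otimes k})^*$ is injective for every $k$.

Given a super-cocommutative super-coalgebra $C$, let $\Gamma_L(C)$ be the group of super-coalgebra maps $C\to U(L)$ under convolution. Let $M$ be an ideal of $L$. By the PBW Theorem, the coinvariants of $U(L)$ under $U(L/M)$ form $U(M)$. Hence the kernel of $\Gamma_L(C)\to\Gamma_{L/M}(C)$ is $\Gamma_M(C)$. This subgroup is abelian if $M$ is abelian, and central if $M$ is central. By induction $\Gamma_L(C)$ is nilpotent (resp., solvable) of length at most $r$.

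Let $\gamma$ be the commutator word, say in $k$ variables, which defines this property. Evaluate it on the $k$ projections $U^{\otimes k}\to U$. The result is the unit element of $\Gamma_L(U^{\otimes k})$. On the other hand it is adjoint, under the pairing, to the comorphism $K[\G]\to K[\G]^{\otimes k}$ of $\gamma:\G^k\to\G$. By the injectivity noted above, this last morphism is trivial.
\end{proof}

\begin{theorem}\label{thm:supergroup}
Let $\G$ be an affine supergroup generated by a finite set $X\subset\Lie(\G)$.
\begin{itemize}
\item[(1)] If $\G_{ev}$ is nilpotent, then $\G$ is solvable.
\item[(2)] If $X$ consists of odd elements, then $\G$ is nilpotent if and only if $\G_{ev}$ is nilpotent.
\end{itemize}
\end{theorem}
\begin{proof}
Suppose that $\G_{ev}$ is nilpotent, and let $L$ be generated by $X$. Then $L_0\subset\Lie(\G_{ev})$ is nilpotent. By Theorem \ref{thm:solvability}, $L$ is solvable. If $X$ consists of odd elements, then $L$ is nilpotent by Theorem \ref{thm:nilpotency}. Now apply Lemma \ref{lem:transfer}. The converse in (2) holds since $\G_{ev}$ is a closed super-subgroup of $\G$.
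\end{proof}

\section{Some counter-examples}\label{sec:counter-examples}

\subsection{}\label{subsec:counter1}
In Theorems \ref{thm:solvability} and \ref{thm:supergroup}, finite generation cannot be omitted. Nor is it enough to assume that the even part is solvable.

\begin{example}\label{ex:metabelian}
Let $\Lambda=\bigoplus_n\Lambda^n$ be the exterior algebra on odd variables $\xi_0,\xi_1,\dots$, and let $e,h,f$ be the standard basis of $\mathfrak{sl}_2$. In the Lie superalgebra $\mathfrak{sl}_2\otimes\Lambda$ consider the subalgebra $M=\bigoplus_{n\ge 1}M[n]$, where
\[ M[n]=\begin{cases}h\otimes\Lambda^n& n\ \text{even},\\(Ke\oplus Kf)\otimes\Lambda^n& n\ \text{odd}.\end{cases} \]
We have $[M[i],M[j]]=M[i+j]$ unless $i$ and $j$ are both even. Hence $M$ is generated by $M[1]$, and each term of its derived series includes $M[n]$ for all large $n$. Thus $M$ is not solvable, although $M_0$ is abelian.

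Let $D$ be the even derivation of $\Lambda$ with $D\xi_i=\xi_{i+1}$, and set $L=KD\ltimes M$. This is generated by the three elements $D$, $e\otimes\xi_0$ and $f\otimes\xi_0$. It is not solvable, although $L_0$ is metabelian.

Give $D$ degree $1$ and $\xi_i$ degree $i+1$. Then $U(L)$ has finite-dimensional graded components, and its graded dual represents a unipotent affine supergroup $\G$. This is generated by the same three elements. It is not solvable, since $L\subset\Lie(\G)$. By the PBW Theorem, $\G_{ev}$ is represented by the graded dual of $U(L_0)$, so it is metabelian by Lemma \ref{lem:transfer}. In the same way $M$ gives a non-solvable unipotent affine supergroup whose even part is abelian.
\end{example}

\subsection{}\label{subsec:counter2}
Neither Condition (ii) nor the polynomial identity can be removed from Theorem \ref{thm:nilpotency}.

\begin{example}\label{ex:others}
(1)\ Let $L=Ka\ltimes K[t]$, where $K[t]$ is a purely odd abelian ideal on which the even element $a$ acts as multiplication by $t$. Then $L$ has two generators and $\dim L_0=1$. It is solvable, in accordance with Theorem \ref{thm:solvability}, but it is neither nilpotent nor finite-dimensional.

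(2)\ De Morais Costa and Petrogradsky \cite{dmcp} constructed an infinite-dimensional Lie superalgebra on two generators in which all even elements and all odd elements are ad-nilpotent. It satisfies (i) and (ii). Theorem \ref{thm:nilpotency} shows that its even part satisfies no polynomial identity, and the same holds for every example of this kind.
\end{example}

\end{document}
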